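\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Smoothing almost isometric actions of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that isometric actions of Kazhdan groups on closed Riemannian manifolds are locally rigid in the $C^1$ topology. We also show that any action of such a group with $(1+\varepsilon)$-bilipschitz generators is conjugate to a smooth isometric action, where $\varepsilon$ depends only on the dimension and on the Kazhdan constant.
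\end{abstract}

\section{Introduction}

In 1961, R. Palais \cite{Pa} proved that a smooth action of a compact Lie group on a closed manifold is locally rigid: every smooth action which is $C^1$-close to it is smoothly conjugate to it. Grove and Karcher \cite{GK} later obtained the conjugacy as a center of mass. Zimmer \cite{Zi} began the extension of this theorem to isometric actions of discrete groups with Kazhdan's property (T). There are many such actions, since $SO(m)$ has dense Kazhdan subgroups for $m\geq5$. Benveniste \cite{Be} proved $C^\infty$ local rigidity for cocompact lattices of higher rank, and Fisher and Margulis \cite{FM} proved it for all Kazhdan groups. They also showed that, for every $k>1$, a $C^k$-small perturbation is conjugate to the original action, with an arbitrarily small loss of regularity.

This leaves out $k=1$, which is the hypothesis of Palais. To our knowledge this case has remained open, even when the perturbed action is smooth. Fisher and Margulis know that their conjugacy is invertible because it is $C^1$-close to the identity, and we will see in Section \ref{sharp} that no such conjugacy need exist when $k=1$. In this paper we settle the case $k=1$, under a hypothesis which does not involve derivatives at all.

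Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n$, and smooth means $C^\infty$. The group $\Gamma$ has property (T), with a finite symmetric generating set $S$ and a Kazhdan constant $\kappa\in(0,1]$. We call an action of $\Gamma$ on $M$ \emph{$\varepsilon$-isometric} if the elements of $S$ act by $(1+\varepsilon)$-bilipschitz homeomorphisms. Nothing is assumed about the other elements of $\Gamma$. A homeomorphism is \emph{$\alpha$-bi-H\"older} if it and its inverse are $\alpha$-H\"older.

\begin{theorem}\label{local}
Let $\rho$ be an isometric action of $\Gamma$ on $M$, let $0<\alpha<1$ and let $\tau>0$. There is $\varepsilon=\varepsilon(M,\kappa,\alpha,\tau)>0$ such that every $\varepsilon$-isometric action $\rho'$ satisfying
\[d\big(\rho(s)x,\rho'(s)x\big)\leq\varepsilon\qquad(s\in S,\ x\in M)\]
is conjugate to $\rho$ by an $\alpha$-bi-H\"older homeomorphism which moves points by at most $\tau$. If $\rho'$ is smooth, the conjugacy can be chosen to be a smooth diffeomorphism.
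\end{theorem}

Every sufficiently $C^1$-small perturbation of $\rho$ satisfies these hypotheses. The method also works when no isometric action is given in advance.

\begin{theorem}\label{global}
Consider an $\varepsilon$-isometric action of $\Gamma$ on $M$.
\begin{enumerate}
\item If the action is smooth and $\varepsilon\leq\kappa/(16n)$, it preserves a smooth Riemannian metric.
\item There is $c(n)>0$ such that, if $\varepsilon\leq c(n)\kappa$, the action is topologically conjugate to an isometric action on a closed smooth Riemannian manifold.
\end{enumerate}
\end{theorem}

For a finite group one can take $S=\Gamma$ and $\kappa=1$. The second statement thus extends to all finite groups and all dimensions, with a non-explicit constant, a theorem of Grillet \cite{Gr} on finite cyclic actions in dimension 3.

Let $|\gamma|$ be the word length, and define the growth rate of a $C^1$ action by
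\[\chi=\lim_{t\to\infty}\frac1t\log\max_{|\gamma|\leq t}\Lip(\gamma).\]
One step in the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH} is that a smooth action with $\chi=0$ is isometric when the group has Lafforgue's \emph{strong} property (T). Infinite hyperbolic groups never have this property \cite{La}. Theorem \ref{global} shows that the usual property (T) is enough.

\begin{corollary}\label{gap}
A smooth action of $\Gamma$ on $M$ with $\chi<\kappa/(34n^2)$ preserves a smooth Riemannian metric. A $C^1$ action with $\chi=0$ is topologically conjugate to a smooth isometric action.
\end{corollary}

Our use of averaging resembles that of \cite{Gr}. For an almost isometric action, a variance estimate along the orbits shows that taking a center of mass reduces the error, so that repeated averaging converges at a geometric rate. The limit needs no derivative estimate to be useful. In \cite{Gr} the variance is controlled because every element of a finite group is almost isometric. Here only the generators are, and property (T) controls the variance. We attach to each point its whole orbit, seen as a vector of a Hilbert space, and we average once at every scale. This reduces the theorems to three propositions.

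The first one is a smoothing criterion. A compact subset $E$ of a real Hilbert space is \emph{$(\delta,r_0)$-flat} if, for every $p\in E$ and $0<r\leq r_0$, there is an affine $n$-plane $L$ through $p$ such that $E\cap B(p,r)$ lies within $\delta r$ of $L$ and $L\cap B(p,r)$ lies within $\delta r$ of $E$. An \emph{$r$-model} of $E$ is a smooth manifold which approximates $E$ at scale $r$, in the sense of Section \ref{flat}.

\begin{restatable}{proposition}{criterion}\label{criterion}
For $0<\alpha<1$ there is $\delta_0(n,\alpha)>0$ with the following property. Let a compact group $K$ act continuously by linear isometries on a Hilbert space $\HH$. Let $E\subset\HH$ be connected, invariant and $(\delta,r_0)$-flat with $0<\delta\leq\delta_0$, and let $r\leq10^{-3}r_0$. Then $E$ has an invariant $r$-model. For every invariant $r$-model $\Sigma$, there is an equivariant $\alpha$-bi-H\"older homeomorphism $h:\Sigma\to E$ which moves points by at most $r$. If $E$ is a smooth $n$-submanifold, $h$ can be chosen to be a smooth diffeomorphism.
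\end{restatable}

The second one provides a compact group over which we can average.

\begin{restatable}{proposition}{holder}\label{holder}
Let $p\geq2n$ and $\varepsilon\leq\kappa/(4p+8n)$. In an $\varepsilon$-isometric action, all the elements of $\Gamma$ are $(1-n/p)$-H\"older, with a constant depending only on $M$ and $p$. If the action is smooth, it preserves a smooth Riemannian metric.
\end{restatable}

By the Arzel\`a--Ascoli theorem, such an action has a \emph{compactification}: a compact metrizable group $K$, a homomorphism $\Gamma\to K$ with dense image, and a continuous action of $K$ on $M$ which induces that of $\Gamma$. We give $K$ its Haar probability measure, and we fix once and for all a smooth isometric embedding $M\subset\R^\ell$. The \emph{orbit embedding} is
\[\iota:M\longrightarrow\HH=L^2(K,\R^\ell),\qquad\iota(x)(k)=kx.\]
It is continuous and injective. It is equivariant for the action $(gu)(k)=u(kg)$ of $K$ on $\HH$, which is linear and isometric.

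\begin{restatable}{proposition}{flatness}\label{flatness}
For every $\delta>0$ there are $c=c(n,\delta)\in(0,\frac1{16n}]$ and $r_0=r_0(M,\delta)>0$ such that, for every compactification of a $c\kappa$-isometric action, the set $\iota(M)$ is $(\delta,r_0)$-flat.
\end{restatable}

\begin{remark}
In the second part of Theorem \ref{global}, we only prove that the new manifold is homeomorphic to $M$. We do not compare the two smooth structures.
\end{remark}

\subsection{Acknowledgements}

Several ideas are borrowed. Section \ref{partcriterion} is an equivariant form of Reifenberg's construction \cite{Re}, as presented in \cite{DT} and, for Hilbert spaces, in \cite{ENV}. Defining a model as a zero set is a device found in \cite{FMN}. Lemma \ref{concentration} is the Gromov--Milman concentration phenomenon \cite{GM}, with the proof of Aida and Stroock \cite{AS}. Averaging over the generators and estimating the higher derivatives of long words come from \cite{FM} and \cite{BFH}. Brown, Damjanovi\'c and Zhang \cite{BDZ} obtained compactness from Sobolev bounds for $C^1$ actions, using strong property (T). Corollary \ref{gap} uses the Binet--Legendre metric \cite{MT}.

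\section{Proof of Theorems \ref{local} and \ref{global}}

This section collects what we need about property (T) and flat sets, and then derives the theorems from the three propositions.

\subsection{Property (T)}

To say that $\kappa$ is a Kazhdan constant means that, for every unitary representation of $\Gamma$ and every vector $u$,
\[\kappa\,\|u-Pu\|\leq\max_{s\in S}\|su-u\|,\tag{T}\label{T}\]
where $P$ is the orthogonal projection on the invariant vectors. The vector $Pu$ plays the role of the center of mass of the orbit of $u$.

\begin{lemma}\label{concentration}
Let $\Gamma$ act on a measure space $X$, preserving the measure, and suppose that $X$ is a countable union of invariant sets of finite measure. Let $\phi:X\to\R$ be measurable with $|\phi\circ s-\phi|\leq\varepsilon$ for $s\in S$, and let $\lambda=\kappa/(2\varepsilon)$. There is an invariant function $\bar\phi$ such that, for every invariant measurable function $f\geq0$,
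\[\int f\,e^{\lambda|\phi-\bar\phi|}\leq4\int f.\]
\end{lemma}

\begin{proof}
We can assume that $X$ has finite measure. Then $P$ is the conditional expectation $\E$ with respect to the invariant sets.

Suppose first that $\phi$ is bounded. Let $t=\pm2^{-j}\lambda$ with $j\geq1$, and let $u=e^{t\phi}$. We have $|u\circ s-u|\leq2|t|\varepsilon u=2^{-j}\kappa u$. Applying (\ref{T}) to $u\mathbf 1_B$ for every invariant set $B$ gives the variance estimate $\E u^2-(\E u)^2\leq4^{-j}\E u^2$, that is,
\[\E e^{2t\phi}\leq(1-4^{-j})^{-1}\big(\E e^{t\phi}\big)^2.\]
By iteration,
\[\E e^{\pm\lambda\phi}\leq\prod_{j=1}^J(1-4^{-j})^{-2^{j-1}}\cdot\big(\E e^{\pm2^{-J}\lambda\phi}\big)^{2^J}.\]
The product is at most $e^{2/3}<2$, and the last factor tends to $e^{\pm\lambda\E\phi}$. Hence $\E e^{\lambda|\phi-\E\phi|}\leq4$, and $\bar\phi=\E\phi$ works.

In general, let $\phi_N$ be the truncation of $\phi$ to $[-N,N]$. It satisfies the same hypothesis. For $N'>N$, a generator changes $\phi_{N'}-\phi_N$ by at most $\varepsilon\mathbf 1_{\{|\phi|>N-\varepsilon\}}$. By (\ref{T}), the sequence $\phi_N-\E\phi_N$ is Cauchy in $L^2$, so a subsequence converges almost everywhere to a function $\psi$. Then $\bar\phi=\phi-\psi$ is invariant, and Fatou's lemma gives the inequality.
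\end{proof}

\subsection{Flat sets}\label{flat}

Let $E$ be $(\delta,r_0)$-flat. We call a plane as in the definition \emph{admissible} at $(p,r)$. We fix one such plane $L_{p,r}$, and we write $\pi_{p,r}$ for the orthogonal projection on it and $\Pi_{p,r}$ for the linear part of $\pi_{p,r}$. Here and in Section \ref{partcriterion}, $C$ denotes constants depending only on $n$, the number $\delta$ is small in terms of $n$, and $r\leq10^{-3}r_0$.

If a disk of radius $r/2$ in an $n$-plane lies within $C\delta r$ of another $n$-plane, the two orthogonal projections have $C\delta$-close linear parts. Comparing with $L_{p,200r}$, we obtain two standard facts.
\begin{itemize}
\item[(F1)] In $B(p,100r)$, each of the sets $E$ and $L_{p,r}$ lies within $C\delta r$ of the other.
\item[(F2)] Let $q\in E\cap B(p,100r)$, and let $\pi$ be the projection on any plane admissible at $(q,r)$ or at $(q,r/2)$. Then $\|D\pi-\Pi_{p,r}\|\leq C\delta$, and $|\pi-\pi_{p,r}|\leq C\delta r$ on $B(p,100r)$.
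\end{itemize}

An \emph{$r$-model with error $\theta$} is a compact smooth $n$-submanifold $\Sigma\subset\HH$ without boundary, at Hausdorff distance at most $\theta r$ from $E$, such that
\begin{equation}\label{chord}
|(I-\Pi_{p,r})(y-z)|\leq\theta|y-z|\qquad\big(p\in E,\ y,z\in\Sigma\cap B(p,5r)\big).
\end{equation}
When the error is not mentioned, it is $1/100$.

\subsection{Reducing the theorems to three propositions}

We first record a consequence of Proposition \ref{holder}. The elements of a compactification are uniform limits of elements of $\Gamma$, so they satisfy the same H\"older bound. Moreover, the Riemannian and Euclidean distances on $M$ are comparable. With $a=1-n/p$ and $C_M$ depending only on $M$ and $p$, this gives
\begin{equation}\label{biholder}
|\iota x-\iota y|\leq C_M\,d(x,y)^a,\qquad\max_{k\in K}d(kx,ky)\leq C_M\,|\iota x-\iota y|^a.
\end{equation}
For the second inequality, apply the H\"older bound to $kk_0^{-1}$, where $k_0$ minimizes $|k_0x-k_0y|$.

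\begin{proof}[Proof of Theorem \ref{global}]
The first part is Proposition \ref{holder} with $p=2n$. For the second part, let $c(n)$ be given by Proposition \ref{flatness} for $\delta=\delta_0(n,1/2)$, and let $K$ be the closure of the image of $\Gamma$ in the homeomorphism group of $M$. Proposition \ref{criterion} applies to $E=\iota(M)$ and gives an equivariant homeomorphism $\iota^{-1}\circ h:\Sigma\to M$. The group $K$ acts on $\Sigma$ by isometries of the Riemannian metric induced by $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $p\geq2n$ with $a=1-n/p\geq\sqrt\alpha$, and fix a small $\delta\leq\delta_0(n,a)$. We take $\varepsilon$ small enough for Propositions \ref{holder} and \ref{flatness}. The closure $K$ of $\{(\rho(\gamma),\rho'(\gamma))\}$ is a compactification of both actions. We get two orbit embeddings $\iota$ and $\iota'$ in the same space $\HH$. Let $\Sigma=\iota(M)$ and $E=\iota'(M)$. Both are invariant, and $E$ is $(\delta,r_0)$-flat.

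\underline{Step 1:} We prove that $\sup_x|\iota x-\iota'x|$ tends to $0$ with $\varepsilon/\kappa$, at a rate depending only on $M$.

Fix $x$ and let $\phi(k)=d(\rho(k)x,\rho'(k)x)$. As $\rho(s)$ is an isometry and is $\varepsilon$-close to $\rho'(s)$, we have $|\phi(sk)-\phi(k)|\leq\varepsilon$. The $\Gamma$-invariant elements of $L^2(K)$ are constant by density. So (\ref{T}) gives $\|\phi-m\|_2\leq\varepsilon/\kappa$, where $m$ is the mean of $\phi$.

Given $t>0$, divide $M$ into $N$ Borel pieces of diameter at most $t$. There is a set $A\subset K$ of measure at least $N^{-2}$ on which $\rho(k)x$ stays in one piece and $\rho'(k)x$ stays in one piece. Fix $k_0\in A$. The H\"older bound of exponent $1/2$ for $\rho'(k_0^{-1})$ shows that $\phi\leq t+C_M\sqrt t$ on $k_0^{-1}A$. Therefore $m\leq t+C_M\sqrt t+N\varepsilon/\kappa$, and
\[|\iota x-\iota'x|\leq\|\phi\|_2\leq t+C_M\sqrt t+(N+1)\varepsilon/\kappa.\]
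It remains to choose $t$ small, and then $\varepsilon$.

\underline{Step 2:} We prove that $\Sigma$ is a model of $E$.

Since $\rho(K)$ consists of isometries, $\iota$ is a smooth isometric embedding. Its second derivatives are bounded in terms of $M\subset\R^\ell$ alone, and $|\iota x-\iota y|\geq d(x,y)/C_M$. So the following holds for every $x$, as soon as $r\leq10^{-3}r_0$ is small enough in terms of $M$ and $\delta$. In $B(\iota x,10r)$, the manifold $\Sigma$ lies within $\delta r$ of its tangent plane $T$ at $\iota x$, and its chords make an angle at most $\delta$ with $T$.

Fix such an $r$, and choose $\varepsilon$ so that $\sup|\iota-\iota'|\leq\delta r$. The disk $L_{\iota'x,r}\cap B(\iota'x,r)$ then lies within $3\delta r$ of $T$, so these two planes have $C\delta$-close directions. Hence $\Sigma$ is an $r$-model with error $C\delta\leq1/100$.

\underline{Step 3:} We construct the conjugacy.

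Let $h:\Sigma\to E$ be given by Proposition \ref{criterion}, and let $\Phi=\iota'^{-1}\circ h\circ\iota$. Then $\Phi\rho(\gamma)=\rho'(\gamma)\Phi$. The map $\iota$ is bilipschitz, so $\Phi$ is $a^2$-bi-H\"older by (\ref{biholder}). We have $|\iota'\Phi x-\iota'x|\leq2r$, hence $d(\Phi x,x)\leq C_M(2r)^a$. This is at most $\tau$ if $r$ was chosen small enough.

If $\rho'$ is smooth, it preserves a smooth metric by Proposition \ref{holder}. Then $\rho'(K)$ lies in the isometry group of this metric, which is a compact Lie group acting smoothly. So $\iota'$ is a smooth embedding, and $h$ and $\Phi$ can be chosen to be smooth diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
For $\eta>\chi$, the formula $\|v\|=\sup_\gamma e^{-\eta|\gamma|}|D\gamma(v)|$ defines a continuous field of norms, since only finitely many $\gamma$ contribute. A generator changes these norms by a factor at most $e^\eta$. Let $B_x\subset T_xM$ be the unit ball. For $\xi\in T_x^*M$, let $q(\xi)$ be the mean of $\xi(v)^2$ over $v\in B_x$. This construction commutes with linear isomorphisms, and $e^{-\eta}B\subset B'\subset e^\eta B$ implies $q_{B'}\leq e^{(2n+2)\eta}q_B$. The generators are thus $e^{(n+1)\eta}$-Lipschitz for the continuous Riemannian metric dual to $q$.

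If $\eta<\kappa/(34n^2)$, then $e^{(n+1)\eta}<e^{\kappa/(17n)}\leq1+\kappa/(16n)$. We approximate this metric by a smooth one and apply the first part of Theorem \ref{global}. If $\chi=0$, we can take $\eta$ as small as we wish and apply the second part.
\end{proof}

\subsection{The conjugacy has no Lipschitz bound}\label{sharp}

Suppose that $\rho$ has an infinite orbit $\Gamma x_0$, and write $|x|$ for the distance to $x_0$ in its Schreier graph. Fix $\eta>0$ and an integer $m$, and choose $r$ so that the balls $B(x,r)$ with $|x|\leq m+1$ are small and disjoint. On each of them, let $\psi^t$ be the flow of the vector field $b(|v|/r)v$ in normal coordinates, where $b$ is a fixed bump function equal to $1$ near $0$ and supported in $[0,1)$. Let $t(x)=\eta\max(m-|x|,0)$. Define $\Psi=\psi^{t(x)}$ on $B(x,r)$, let $\Psi$ be the identity elsewhere, and let $\rho'=\Psi\rho\Psi^{-1}$.

Isometries intertwine these flows. So $\rho'(s)=\rho(s)\circ\psi^{t(sx)-t(x)}$ on $B(x,r)$ for $|x|\leq m$, and $\rho'(s)=\rho(s)$ elsewhere. The smooth action $\rho'$ is therefore at $C^1$ distance $O(\eta)$ from $\rho$, uniformly in $m$. But if $|\gamma x_0|=m$, the derivative of $\rho'(\gamma)$ at $x_0$ contracts by $e^{-\eta m}$. Every conjugacy $\Phi$ between $\rho$ and $\rho'$ thus satisfies $\Lip(\Phi)\Lip(\Phi^{-1})\geq e^{\eta m}$, which is arbitrarily large.

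\section{The smoothing criterion}\label{partcriterion}

We now prove the first proposition, with the conventions of Section \ref{flat}.

\criterion*

\subsection{Averaged projections}

\begin{lemma}\label{projection}
On $U_r=\{z:\operatorname{dist}(z,E)<10r\}$ there is a smooth equivariant map $\sigma_r:U_r\to\HH$ such that, for every $p\in E$, we have on $B(p,10r)$
\[|\sigma_r-\pi_{p,r}|\leq C\delta r,\qquad\|D\sigma_r-\Pi_{p,r}\|\leq C\delta,\tag{$\star$}\label{star}\]
and $\|D^2\sigma_r\|\leq C\delta/r$.
\end{lemma}

\begin{proof}
Let $(p_i)$ be a maximal $r$-separated subset of $E$. By (F1), at most $C$ of these points lie in any ball $B(p,40r)$. Take a smooth function $b\geq0$ equal to $1$ on $[0,11]$ and supported in $[0,20)$. Dividing the functions $b(|z-p_i|/r)$ by their sum gives a partition of unity $(\omega_i)$ on $U_r$, with $\|D^j\omega_i\|\leq C_jr^{-j}$. Let $\sigma=\sum\omega_i\pi_{p_i,r}$. Since
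\[\sigma-\pi_{p,r}=\sum_i\omega_i\,(\pi_{p_i,r}-\pi_{p,r}),\]
the three estimates for $\sigma$ follow from (F2).

For $k\in K$, the plane $k^{-1}L_{kp,r}$ is admissible at $(p,r)$. By (F2) again, the maps $k^{-1}\sigma k$ satisfy the three estimates uniformly in $k$. These estimates are convex conditions, so they hold for the center of mass
\[\sigma_r(z)=\int_Kk^{-1}\sigma(kz)\,dk.\]
This map is equivariant. It is smooth because the derivatives of each order of the integrand are uniformly bounded.
\end{proof}

\begin{lemma}\label{model}
The set $E$ has an invariant $r$-model with error $C\delta$.
\end{lemma}

\begin{proof}
On $B(p,10r)$, the self-adjoint operator $D\sigma_r(z)^*D\sigma_r(z)$ is $C\delta$-close to $\Pi=\Pi_{p,r}$. Let $Q(z)$ be its spectral projection for the interval $[0,1/2]$. Writing $Q(z)$ as a Cauchy integral over the circle of radius $1/2$, we see that $Q$ is smooth and that $\|Q-(I-\Pi)\|\leq C\delta$ and $\|DQ\|\leq C\delta/r$. The set
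\[\Sigma=\big\{z\in U_r:Q(z)(z-\sigma_r(z))=0\big\}\]
is invariant.

Take $p$ as origin and write $z=u+v$, with $u\in L_{p,r}$ and $v\perp L_{p,r}$. The projection $I-\Pi$ is injective on the range of $Q(z)$. In $B(p,10r)$, the equation of $\Sigma$ is therefore $(I-\Pi)Q(z)(z-\sigma_r(z))=0$. By (\ref{star}), it has the form
\[v=G(u+v),\qquad|G|\leq C\delta r,\qquad\|DG\|\leq C\delta.\]
Every solution has $|v|\leq C\delta r$, so $\Sigma$ lies within $C\delta r$ of $E$ by (F1). For $|u|<9r$, the contraction principle gives exactly one solution $v=g(u)$. The function $g$ is smooth by the implicit function theorem, with $|g|\leq C\delta r$ and $\|Dg\|\leq C\delta$.

So $\Sigma$ agrees with the graph of $g$ in $B(p,8r)$. It is thus a smooth submanifold which satisfies (\ref{chord}) and passes within $C\delta r$ of $p$. It is compact because it is covered by the finitely many compact sets $\Sigma\cap\overline B(p_i,2r)$.
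\end{proof}

\subsection{Passing from one scale to the next}

The point of the next lemma is that the error of the new model does not depend on the error of the old one.

\begin{lemma}\label{step}
There is $C_1=C_1(n)$ with the following property. Let $\Sigma$ be an $r$-model with error $\theta\leq1/100$, and let $\sigma$ be a smooth map satisfying \eqref{star}. For $y,z\in\Sigma$,
\[|\sigma y-y|\leq(\theta+C_1\delta)r,\qquad|\sigma y-\sigma z-(y-z)|\leq(\theta+C_1\delta)|y-z|.\]
Moreover, $\sigma$ maps $\Sigma$ diffeomorphically onto an $(r/2)$-model with error $C_1\delta$.
\end{lemma}

\begin{proof}
Given $y\in\Sigma$, choose $p\in E$ with $|y-p|\leq\theta r$. The point $\pi_{p,r}y$ is within $\theta r$ of $y$, within $\delta r$ of $E$, and within $C\delta r$ of $\sigma y$. This proves the first inequality, and shows that $\sigma(\Sigma)$ lies within $C\delta r$ of $E$.

For any $p\in E$ and $y,z\in\Sigma\cap B(p,5r)$, integrating (\ref{star}) along a segment gives
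\begin{equation}\label{increment}
|\sigma y-\sigma z-\Pi_{p,r}(y-z)|\leq C\delta|y-z|.
\end{equation}
With (\ref{chord}), this proves the second inequality when $|y-z|\leq4r$. When $|y-z|>4r$, it follows from the first. So $\sigma$ is smooth and bilipschitz on $\Sigma$, hence an embedding.

If $\sigma y$ and $\sigma z$ lie in $B(p,5r/2)$, then $y$ and $z$ lie in $B(p,5r)$. Thus (\ref{increment}) and (F2) give (\ref{chord}) for $\sigma(\Sigma)$ at scale $r/2$, with error $C\delta$.

It remains to show that $\sigma(\Sigma)$ passes within $C\delta r$ of every $p\in E$. Choose $y_0\in\Sigma$ with $|y_0-p|\leq\theta r$. By (\ref{chord}), $\pi_{p,r}$ is a local diffeomorphism from $\Sigma\cap B(p,5r)$ to $L_{p,r}$. It sends the points of $\Sigma$ at distance $4r$ from $p$ outside the disk $\Delta=L_{p,r}\cap B(\pi_{p,r}y_0,3r)$. As $\Sigma$ is compact, the image of $\Sigma\cap B(p,4r)$ meets $\Delta$ in a non-empty set which is open and closed in $\Delta$. So this image contains $\Delta$. In particular $p=\pi_{p,r}y$ for some $y\in\Sigma\cap B(p,4r)$, and then $|\sigma y-p|\leq C\delta r$.
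\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Lemma \ref{model} gives an invariant $r$-model. Let $\Sigma_0$ be any invariant $r$-model, let $r_j=2^{-j}r$, and let $\Sigma_{j+1}=\sigma_{r_j}(\Sigma_j)$. We assume that $\beta=2C_1\delta\leq1/50$, so that Lemma \ref{step} applies at every step. The first step is bilipschitz and moves points by at most $r/50$. For $j\geq1$, the map $\sigma_{r_j}$ moves the points of $\Sigma_j$ by at most $\beta r_j$, and multiplies their distances by factors in $[1-\beta,1+\beta]$.

The compositions therefore converge uniformly to a continuous equivariant map $h$, which moves points by at most $r$. Its image is $E$, because $\Sigma_j$ converges to $E$ for the Hausdorff distance.

Let $y,z\in\Sigma_0$ be distinct, and let $t$ be the distance between their images in $\Sigma_1$. For every $j\geq0$,
\[(1-\beta)^jt-2\beta r_j\leq|hy-hz|\leq(1+\beta)^jt+2\beta r_j.\]
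If $t\geq r$, we take $j=0$ and get $t/2\leq|hy-hz|\leq2t$. If $t<r$, we take on the right the least $j$ with $r_j\leq t$, and on the left the least $j$ with $r_j\leq(1-\beta)^jt$. This gives
\[C^{-1}(t/r)^{1/\log_2(2-2\beta)}\leq\frac{|hy-hz|}{r}\leq C\,(t/r)^{1-\log_2(1+\beta)}.\]
Both exponents tend to $1$ as $\delta$ tends to $0$. So $h$ is an $\alpha$-bi-H\"older homeomorphism if $\delta_0$ is small enough.

Suppose finally that $E$ is a smooth submanifold. The nearest point projection on $E$ is smooth and equivariant near $E$, and its derivative at $p\in E$ is the projection on $T_pE$. For large $j$, the plane $p+T_pE$ is admissible at $(p,r_j)$ for all $p$. By (F2), the nearest point projection then satisfies (\ref{star}) at scale $r_j$. By Lemma \ref{step}, it embeds the closed $n$-manifold $\Sigma_j$ in the connected $n$-manifold $E$, so it is a diffeomorphism between them. We stop the construction with this map.
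\end{proof}

\section{Almost isometric actions of Kazhdan groups}

We now check that the criterion applies to $\varepsilon$-isometric actions. We start with the second proposition.

\holder*

\subsection{A bound on all the derivatives}

By Rademacher's theorem, there is an invariant subset of $M$ of full measure on which all the elements of $\Gamma$ are differentiable. So $\Gamma$ acts almost everywhere on $T^*M$, sending $\xi\in T_x^*M$ to $\gamma\xi=\xi\circ(D_x\gamma)^{-1}\in T^*_{\gamma x}M$. The Jacobians on the base and on the fiber cancel, so this action preserves the Liouville measure $\mu$. The function $\phi=\log|\xi|$ satisfies $|\phi\circ s-\phi|\leq\varepsilon$. We have $\lambda=\kappa/(2\varepsilon)\geq2p+4n\geq8n$.

\begin{proof}[Proof of the H\"older bound in Proposition \ref{holder}]
\underline{Step 1:} We construct a finite invariant measure on $T^*M$.

The function $w=\min(1,e^{-2n\phi})$ is positive and belongs to $L^1(\mu)\cap L^2(\mu)$. It satisfies $|w\circ s-w|\leq4n\varepsilon w\leq\kappa w/4$. The set $B=\{Pw=0\}$ is invariant, so $P(w\mathbf 1_B)=\mathbf 1_BPw=0$. Then (\ref{T}) gives $\|w\mathbf 1_B\|_2\leq\|w\mathbf 1_B\|_2/4$, and $B$ is negligible. The sets $\{|Pw|>1/j\}$ are invariant and have finite measure, so Lemma \ref{concentration} applies. We write $\phi=\bar\phi+\psi$.

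The function $\bar w=\min(1,e^{-2n\bar\phi})$ is invariant, and $w/\bar w$ lies between $e^{-2n|\psi|}$ and $e^{2n|\psi|}$. On an invariant set $A$ of finite measure, the Cauchy--Schwarz inequality gives
\[\Big(\int_A\bar w\Big)^2\leq\int_Aw\cdot\int_A\bar w\,e^{2n|\psi|}\leq4\int w\cdot\int_A\bar w.\]
Thus $\nu=\bar w\mu$ is an invariant measure of mass at most $4\int w\,d\mu$, and
\begin{equation}\label{nu}
w\mu\leq e^{2n|\psi|}\nu,\qquad\int e^{\lambda|\psi|}\,d\nu\leq16\int w\,d\mu.
\end{equation}

\underline{Step 2:} We bound the distortion of an arbitrary $\gamma\in\Gamma$.

We have $\phi\circ\gamma-\phi=\psi\circ\gamma-\psi$. By (\ref{nu}), H\"older's inequality and the invariance of $\nu$,
\begin{align*}
\int e^{(p+n)|\phi\circ\gamma-\phi|}\,w\,d\mu&\leq\int e^{(p+n)|\psi\circ\gamma|}\,e^{(p+3n)|\psi|}\,d\nu\\
&\leq\int e^{(2p+4n)|\psi|}\,d\nu\leq16\int w\,d\mu.
\end{align*}
The function $\phi\circ\gamma-\phi$ is constant on rays and $w$ depends only on $|\xi|$. For the normalized measure on the unit cotangent bundle, we obtain
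\[\int_{S^*M}\max\big(|\gamma\xi|,|\gamma\xi|^{-1}\big)^{p+n}\leq16.\tag{$\ast$}\label{moment}\]

\underline{Step 3:} We deduce a Sobolev bound.

Let $T_x$ be the linear map $\xi\mapsto\gamma\xi$ on $T_x^*M$, and let $J(x)=|\det T_x|^{-1}$ be the Jacobian of $\gamma$. Up to a constant depending on $n$ and $p$, the number $\|T_x\|^{p+n}$ is at most the mean of $|T_x\xi|^{p+n}$ on the unit sphere. By integration in polar coordinates, $J(x)$ is the mean of $|T_x\xi|^{-n}$. So (\ref{moment}) bounds $\|T_x\|$ in $L^{p+n}(M)$ and $J$ in $L^{(p+n)/n}(M)$. By H\"older's inequality,
\[\int_M\|D(\gamma^{-1})\|^p=\int_M\|T_x\|^pJ(x)\,dx\leq C(M,p).\]
Morrey's inequality, applied to $\gamma^{-1}:M\to\R^\ell$, gives the H\"older bound.
\end{proof}

\subsection{Smooth actions}

In this subsection the action is smooth, and constants may depend on it. We write $\nabla^k\gamma$ for the $(k-1)$-th covariant derivative of $D\gamma$.

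\begin{lemma}\label{slow}
For every $k\geq1$ and $\eta>0$, we have $|\nabla^k\gamma|\leq C_{k,\eta}\,e^{\eta|\gamma|}$.
\end{lemma}

\begin{proof}
Fix an integer $t$. Let $\Lambda=\max_{|\gamma|\leq t}\Lip(\gamma)\geq1$ and $b_k(m)=\max_{|\gamma|\leq mt}\sup|\nabla^k\gamma|$. Then $b_1(m)\leq\Lambda^m$, and the chain rule gives
\[b_k(m+1)\leq\Lambda\,b_k(m)+C_{k,t}\sum b_{j_1}(m)\cdots b_{j_i}(m),\]
where the sum is over $j_1+\dots+j_i=k$ with $i\geq2$. By induction on $k$, we get $b_k(m)\leq C_{k,t}(1+m)^{k-1}\Lambda^{km}$. As $\Lambda^{1/t}$ tends to $e^\chi$, it follows that $|\nabla^k\gamma|\leq C_{k,\eta}e^{(k\chi+\eta)|\gamma|}$.

It remains to show that $\chi=0$. Let $B=1+\sup|\nabla^2\gamma|+\sup|D\gamma|^2$. The image under $\gamma$ of a unit speed geodesic is a curve in $\R^\ell$ with acceleration at most $CB$. Taylor's formula and the H\"older bound of exponent $1/2$ give $u\,|D\gamma|\leq Cu^{1/2}+CBu^2$ for $0<u\leq1$. With $u=B^{-2/3}$, this reads $|D\gamma|\leq CB^{1/3}$. Hence $\chi\leq2\chi/3$, and $\chi=0$.
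\end{proof}

\begin{proof}[End of the proof of Proposition \ref{holder}]
Starting from $q_0(\xi)=|\xi|^2$, we take successive centers of mass:
\[q_{t+1}=Aq_t,\qquad Au=\frac u2+\frac1{2|S|}\sum_{s\in S}u\circ s.\]
Each $q_t$ is a convex combination of the quadratic forms $|\gamma\xi|^2$ with $|\gamma|\leq t$.

The measure $\nu'=e^{-4\bar\phi}\nu$ is invariant, and $\int q_0^2\,d\nu'=\int e^{4\psi}\,d\nu$ is finite. On $L^2(\nu')$, the operator $A$ is self-adjoint and non-negative, and
\[\langle u-Au,u\rangle=\frac1{4|S|}\sum_{s\in S}\|u\circ s-u\|^2\geq\frac{\kappa^2}{4|S|}\|u-Pu\|^2.\]
So $\|q_t-Pq_0\|\leq C\theta^t$, with $\theta=1-\kappa^2/(4|S|)<1$. By (\ref{nu}) and the Cauchy--Schwarz inequality, using $4n+4\leq\lambda$,
\[\int\frac{|q_{t+1}-q_t|}{q_0}\,w\,d\mu\leq\int|q_{t+1}-q_t|\,e^{-2\bar\phi}\,e^{(2n+2)|\psi|}\,d\nu\leq C\theta^t.\]
In other words, $q_{t+1}-q_t$ decays exponentially in $L^1(S^*M)$. By Lemma \ref{slow}, its $C^k$ norms on $S^*M$ grow subexponentially. For each $k$ there is $b>0$ for which the interpolation inequality $\|u\|_{C^k}\leq C\|u\|_{L^1}^b\|u\|_{C^{k+1}}^{1-b}$ holds. So $q_t$ converges in every $C^k(S^*M)$ to a smooth field $q$ of non-negative quadratic forms. It equals $Pq_0$ almost everywhere, so it is invariant.

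By convexity and (\ref{moment}), we have $\int_{S^*M}q_t^{-n}\leq16$. By Fatou's lemma, $q^{-n}$ is integrable on $S^*M$. If $q$ vanished at a point $\xi_0\in S^*M$, we would have $q\leq C\operatorname{dist}(\cdot,\xi_0)^2$. This contradicts integrability, as $S^*M$ has dimension $2n-1$. So $q$ is positive definite, and its dual is a smooth invariant Riemannian metric.
\end{proof}

\subsection{Flatness of the orbit embedding}

\flatness*

A single element of $K$ can distort a small ball very much, as Section \ref{sharp} shows. We will see that, for a given ball of the averaged distance, most elements map it almost isometrically into $M$.

\begin{proof}
We have $\lambda=1/(2c)$, so we can take $\lambda$ as large as we wish in terms of $n$ and $\delta$. Consider the distance
\[\bar d(x,y)=\Big(\int_Kd(kx,ky)^2\,dk\Big)^{1/2},\]
which is continuous and therefore defines the topology of $M$. Fix a small $\eta=\eta(n,\delta)<1/16$. We choose $r_0$ so that the exponential maps of $M$ are $(1+\eta)$-bilipschitz on balls of radius $5r_0$, and so that
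\begin{equation}\label{compare}
(1-\eta)\,\bar d(x,y)\leq|\iota x-\iota y|\leq\bar d(x,y)\qquad\text{whenever }|\iota x-\iota y|\leq4r_0.
\end{equation}
By (\ref{biholder}) with $p=2n$, this can be done in terms of $M$ and $\eta$ only.

\underline{Step 1:} We prove that distances are concentrated along the orbits.

For $x\neq y$, let $R(k)=d(kx,ky)/\bar d(x,y)$. Lemma \ref{concentration} applies to $\phi=\log R$ and to the action of $\Gamma$ on $K$ by left translations. Here $\bar\phi$ is a constant, and the functions $e^{\pm(\phi-\bar\phi)}$ have $L^2$ norm at most $4^{1/\lambda}$. Since $\|R\|_2=1$ and $\|R^{-1}\|_2\geq1$, we get $e^{\lambda|\bar\phi|}\leq4$. Hence $\int_Ke^{\lambda|\phi|}\leq16$, and for $t\geq1$,
\begin{equation}\label{tail}
\operatorname{Prob}\big(\max(R,R^{-1})\geq t\big)\leq16\,t^{-\lambda}.
\end{equation}

\underline{Step 2:} We prove that a closed $\bar d$-ball of radius $t\leq2r_0$ is covered by $N=20^n$ closed $\bar d$-balls of radius $t/2$.

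Otherwise, it contains $N+1$ points at mutual distances at least $t/2$. If $\lambda$ is large, (\ref{tail}) provides an element $k$ such that $1/2\leq R(k)\leq2$ for all the pairs formed from these points and the center. We obtain $N+1$ points of $M$, at mutual distances at least $t/4$, in a closed ball of radius $2t$. A comparison of Euclidean volumes allows at most $(1+16(1+\eta))^n\leq N$ such points.

\underline{Step 3:} Let $x\in M$ and $r\leq r_0$, and let $Z$ be the closed $\bar d$-ball of center $x$ and radius $2r$. We find $k\in K$ such that
\begin{equation}\label{rough}
|d(ky,kz)-\bar d(y,z)|\leq8\eta r\qquad(y,z\in Z).
\end{equation}

Let $Z_j$ be a maximal $2^{-j}r$-separated subset of $Z$. By Step 2, it has at most $N^{j+3}$ points. To each $y\in Z_{j+1}$ we assign a parent $y'\in Z_j$ with $\bar d(y,y')\leq2^{-j}r$. Choose $J\geq1$ with $\sum_{j\geq J}2^{-j/2}\leq\eta$. We require two things of $k$:
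\begin{itemize}
\item $|R(k)-1|\leq\eta$ for every pair of distinct points of $Z_J$;
\item $d(ky,ky')\leq2^{-j/2}r$ for every $j\geq J$ and every $y\in Z_{j+1}$.
\end{itemize}
By (\ref{tail}), the probability that one of these conditions fails is at most
\[16N^{2J+6}(1+\eta)^{-\lambda}+16\sum_{j\geq J}N^{j+4}\,2^{-j\lambda/2}.\]
This is less than $1$ for large $\lambda$, so such a $k$ exists. A point $y\in Z_j$ with $j\geq J$ has an ancestor $y^*\in Z_J$, and both $\bar d(y,y^*)$ and $d(ky,ky^*)$ are at most $\eta r$. As $Z$ has diameter at most $4r$, this proves (\ref{rough}) on the dense subset $\bigcup_{j\geq J}Z_j$. It holds on $Z$ by continuity.

\underline{Step 4:} We construct an admissible plane at $(\iota x,r)$.

By (\ref{rough}), the continuous function $z\mapsto\bar d(x,k^{-1}z)$ does not take the value $2r$ on the open ball $B(kx,(2-8\eta)r)$ of $M$. This ball is connected, so it is contained in $kZ$. Let $f=\exp_{kx}^{-1}\circ k:Z\to\R^n$. Then $f(x)=0$, and $f(Z)$ contains the ball of radius $3r/2$. By (\ref{compare}) and (\ref{rough}), the distances $|f(y)-f(z)|$ and $|\iota y-\iota z|$ differ by at most $C\eta r$, where $C$ again depends only on $n$. By polarization,
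\[\big|\langle\iota y-\iota x,\iota z-\iota x\rangle-\langle f(y),f(z)\rangle\big|\leq C\eta r^2\qquad(y,z\in Z).\]
Let $(e_i)$ be an orthonormal basis of $\R^n$ and choose $y_i\in Z$ with $f(y_i)=re_i$. Define a linear map $T:\R^n\to\HH$ by $Te_i=(\iota y_i-\iota x)/r$. Expanding the squares, we get
\[\|T^*T-I\|\leq C\eta,\qquad|\iota y-\iota x-Tf(y)|^2\leq C\eta r^2\qquad(y\in Z).\]

Let $L=\iota x+T(\R^n)$, which is an $n$-plane. By (\ref{compare}), the set $\iota(M)\cap B(\iota x,r)$ is contained in $\iota(Z)$, so it lies within $C\sqrt\eta\,r$ of $L$. Conversely, a point of $L\cap B(\iota x,r)$ has the form $\iota x+Tv$ with $|v|<3r/2$. Then $v=f(y)$ for some $y\in Z$, and this point lies within $C\sqrt\eta\,r$ of $\iota y$. It suffices to have chosen $\eta$ with $C\sqrt\eta\leq\delta$.
\end{proof}

\end{document}
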